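# Positive Bakry–Émery Ricci curvature on all simply connected manifolds of dimension at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed simply connected manifold of dimension $n\ge5$ admits a metric $g$ and a function $f$ with $\operatorname{Ric}_g+\operatorname{Hess}f>0$. For any fundamental group, existence in a given dimension $n\ge5$ depends only on $(\pi_1,w_1,w_2)$. We deduce that a question of Wei and Wylie has a negative answer in every dimension $n\ge5$. We also show that finiteness of $\pi_1$ is not sufficient for existence in any dimension $n\geq 4$.

## 1. Introduction

Write $\operatorname{Ric}_f=\operatorname{Ric}_g+\operatorname{Hess}_gf$. Wei and Wylie [WW, Question 7.5] asked whether a complete manifold with $\operatorname{Ric}_f\ge0$ and bounded $f$ must admit a metric with $\operatorname{Ric}\ge0$.

### Previous results

A closed manifold with $\operatorname{Ric}_f>0$ has finite fundamental group [Lo]. The strongest existence results known to me are the following.

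- Reiser and Tripaldi [RT] constructed $\operatorname{Ric}_f>0$ on all closed simply connected spin 5-manifolds, on certain non-spin 5-manifolds, and on certain highly connected manifolds. They proved a gluing theorem and a connected sum theorem. They also proved a surgery theorem for round, totally geodesic spheres along which $df=0$.
- Li [Li] constructed $\operatorname{Ric}_f>0$ on all homotopy spheres of dimension at least 7. His main theorem is that homotopy spheres with nonzero $\alpha$-invariant are counterexamples to the Wei–Wylie question. These exist in dimensions $8k+1$ and $8k+2$, $k\ge1$.

### New results

**Theorem A.** *Every closed simply connected manifold of dimension $n\ge5$ admits $\operatorname{Ric}_f>0$. More generally, suppose that a closed connected manifold $X$ of dimension $d\ge3$ admits $\operatorname{Ric}_f>0$. Then so does every closed connected manifold of dimension $n\ge d+2$ with fundamental group $\pi_1X$.*

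Taking $X=S^3/\Gamma$ covers all cyclic and binary polyhedral fundamental groups in all dimensions $n\ge5$. Taking $X=SU(m)/\Gamma$ covers any given finite group in all large dimensions. By Lott's warped product construction [Lo], for each manifold $M$ in Theorem A the product $M\times S^q$ has a metric with $\operatorname{Ric}>0$ for all large $q$.

**Theorem B.** *For every $n\ge5$ there is a closed $n$-manifold that admits $\operatorname{Ric}_f>0$ but no metric of nonnegative scalar curvature, and hence none with $\operatorname{Ric}\ge0$. It can be chosen simply connected if $n\equiv0,1,2,4\pmod 8$.*

There is no such manifold in dimension at most 3, where closed manifolds with finite fundamental group are spherical. I do not settle the four-dimensional case of Theorem A or Theorem B.

Call a compact manifold **positive** if it carries a pair $(g,f)$ with $\operatorname{Ric}_f>0$ for which the boundary, possibly empty, is convex: $\mathrm{II}\ge0$. No boundary condition is imposed on $f$. The geometric core of the paper is the next result.

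**Theorem C.** *Let $W^+$ be obtained from a nonempty compact manifold $W$ by attaching a handle of index $k\ge3$. Then $W$ is positive if and only if $W^+$ is positive.*

In particular, on closed $n$-manifolds, every surgery on a $p$-sphere with $2\le p\le n-3$ preserves positivity. Indeed, it removes handles of indices $n,n-p$ and attaches handles of indices $p+1,n$. This removes the geometric hypotheses from [RT, Theorem C].

The **type** (normal 1-type) of a connected manifold $M$ is the isomorphism class of $(\Gamma,w_1,w_2)$, where $\Gamma=\pi_1M$ and $w_1\in H^1(\Gamma;\mathbb Z/2)$ is the orientation character. If the universal cover is spin, $w_2\in H^2(\Gamma;\mathbb Z/2)$ is the unique class pulling back to $w_2(M)$. Otherwise we put $w_2=\infty$.

**Theorem D.** *Let $M,M'$ be compact connected manifolds of the same dimension $n\ge5$ and the same type. Then $M$ is positive if and only if $M'$ is.*

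The dimension bound in Theorem A must depend on the group.

**Theorem E.** *Let $M^n$ be closed and connected, with $\operatorname{Ric}_f\ge0$ and finite fundamental group. Then every nontrivial subgroup of $\pi_1M$ has a nontrivial complex representation of dimension at most $8\cdot28^{6n}$.*

Every finite group is the fundamental group of a closed $n$-manifold when $n\ge4$, and Theorem E excludes all large alternating groups. The bound does not depend on $f$, unlike the restrictions on fundamental groups in [Ja].

Section 8 gives a negative answer to the question in [Li] of whether the finite-dimensional threshold of a Hitchin sphere equals 4.

## 2. Collars and caps

We use the outward normal $\nu$, with $\mathrm{II}(X,Y)=g(\nabla_X\nu,Y)$ and $H^f=\operatorname{tr}\mathrm{II}-\nu(f)$. Scaling $g$ by a constant does not change the tensor $\operatorname{Ric}_f$. We use two elementary facts.

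*Strict convexity.* A positive manifold may be assumed to have $\mathrm{II}>0$. Replace $g$ by $e^{2\delta\psi}g$, where $\nu(\psi)>0$ and $\delta>0$ is small.

*Rounding corners.* Suppose that two strictly convex faces of a compact domain $\{\psi_1\le0,\ \psi_2\le0\}$ meet transversally. After replacing $\psi_i$ by $e^{C\psi_i}-1$, both functions have positive Hessian near the corner. Their regularized maximum then has positive Hessian there. So the corner can be rounded with $\mathrm{II}>0$, without changing $(g,f)$.

The next lemma uses the mechanism of Li's cylinder construction: an increasing family of metrics makes a large potential useful.

**Lemma 2.1 (collar).** *Let $W$ be positive with boundary $N$. Let $h$ be any metric on $N$ and let $s_0\in\mathbb R$. Then $W\cup(N\times[s_0,\infty))$ carries a metric $g$ and functions $f_0,\rho$ such that:*

1. *on $N\times[s_0,\infty)$ we have $g=ds^2+e^{2s}h$, $f_0=0$ and $\rho=e^s$, so that $\operatorname{Hess}\rho=\rho g$ there;*
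2. *$\operatorname{Ric}_{f_0+\lambda\rho}>0$ on $W$ for all sufficiently large $\lambda$.*

*Proof.* Start with $(g,f)$ having $\mathrm{II}>0$, and scale so that $g|_N<e^{2s_0}h$. Put $s_1=s_0-1$. In normal coordinates near $N=\{s=s_1\}$, write $g=ds^2+h_s$ for $s_1-2\delta\le s\le s_1$, with $\partial_sh_s>0$.

Extend $h_s$ smoothly so that $\partial_sh_s>0$ throughout and $h_s=e^{2s}h$ for $s\ge s_0$. To do this, extend the two prescribed derivatives a short distance into $[s_1,s_0]$, cut them off, and add $\beta(s)D$. Here $\beta>0$ on $(s_1,s_0)$ has integral one and is flat at the endpoints. The tensor $D$ is determined by the required increment $e^{2s_0}h-h_{s_1}>0$. It is positive definite if the cutoff intervals are short.

Extend $f$ to a function $f_0$ vanishing for $s\ge s_0$. Choose $\rho=\rho(s)$ constant for $s\le s_1-\delta$, with $\rho''>0$ for $s>s_1-\delta$ and $\rho=e^s$ for $s\ge s_0$. Extend it by a constant over the interior. Then
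$$\operatorname{Hess}\rho=\rho''ds^2+\tfrac12\rho'\,\partial_sh_s$$
is nonnegative everywhere and positive definite on the compact set $N\times[s_1,s_0]$. This gives (2) on $W\cup(N\times[s_1,s_0])$, which we identify with $W$. ∎

We use the following result in the next lemma.

**Gluing theorem** [RT, Theorem A]. *Suppose two weighted manifolds with $\operatorname{Ric}_f>0$ are glued by an isometry of compact boundary components that matches the potentials. If $\mathrm{II}_1+\mathrm{II}_2\ge0$ and $H^{f_1}+H^{f_2}\ge0$, then the union has a smooth weighted metric with $\operatorname{Ric}_f>0$. It agrees with the given ones outside an arbitrarily small neighbourhood of the seam.*

The cap below is a variant of the one in [Li, Lemma 4.1].

**Lemma 2.2 (cap).** *Let $m\ge2$. Suppose that $dt^2+e^{2t}g_{S^m}$, with a potential $u(t)$, has $\operatorname{Ric}_u>0$ on $[1,2]\times S^m$. Attach $D^{m+1}$ at $t=2$ by the identity. The resulting disc has a weighted metric of positive Bakry–Émery curvature that agrees with the given one for $t\le3/2$.*

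*Proof.* For $dt^2+a(t)^2g_{S^m}$, the eigenvalues of $\operatorname{Ric}_u$ are
$$u''-m\frac{a''}a,\qquad -\frac{a''}a+\frac{(m-1)(1-a'^2)+u'aa'}{a^2}.$$
For $t\ge2$, continue $u$ linearly with slope $\Lambda=u'(2)$, and set $a=e^2\cos(\delta e^{-2}(t-2))$. Choose $0<\delta<1/2$ with $(m-1)(1-\delta^2)>|\Lambda|e^2\delta$. Both eigenvalues are then positive until $a$ reaches zero. At $t=2$ the second fundamental forms sum to the boundary metric, and the weighted mean curvatures sum to $m$.

Stop when $a=\eta$ is small. Attach a small ball in the unit sphere $S^{m+1}$ whose boundary has radius $\eta$, with the matching constant potential. Put $b=(\sqrt{1-\eta^2}-\delta)/\eta$. At this seam the second fundamental forms sum to at least $b$ times the metric, and the weighted mean curvatures sum to at least $mb-\Lambda$. Both are positive for small $\eta$. Apply the gluing theorem at the two seams. ∎

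## 3. Attaching a handle

We prove that positivity of $W$ implies positivity of $W^+$. Put $l=n-k$, and let $S^{k-1}\times\mathbb R^l\hookrightarrow N=\partial W$ be the attaching embedding. Write $y$ for the coordinate on $\mathbb R^l$ and $g_S$ for the unit metric on $S^{k-1}$.

If $l=0$, apply Lemma 2.1 with $s_0=0$ and $h=g_S$ on the attaching component. Truncate at $s=2$, take $\lambda$ large, and apply Lemma 2.2. From now on assume $l\ge1$.

We will grow a tube out of $W$, keeping both the boundary and the function $\rho$ convex, until the tube becomes a product. Only then do we choose the potential and cap one factor.

**Step 1: a model tube.** Let $r$ be the distance from the origin of hyperbolic space $\mathbb H^l$, with $\mathbb H^1=\mathbb R$. Put $\sigma=\cosh r-1$. Choose a smooth function $\zeta:\mathbb R\to[0,1]$ equal to 1 for $t\le0$ and to 0 for $t\ge1$. On $\mathbb R\times S^{k-1}\times\mathbb H^l$ define
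$$g'=(1+\zeta\sigma)^2(dt^2+e^{2t}g_S)+g_{\mathbb H^l},\qquad \rho'=e^t+(\zeta e^t+1-\zeta)\sigma .$$
Along $r=0$ the metric has the same 1-jet as the product metric. There
$$\operatorname{Hess}_{g'}\rho'=e^t(dt^2+e^{2t}g_S)+(\zeta e^t+1-\zeta)g_{\mathbb H^l}>0.$$
Fix $r_0>0$ such that $\operatorname{Hess}_{g'}\rho'>0$ on $\{0\le t\le2,\ r\le r_0\}$. The side $r=r_0$ has $\mathrm{II}\ge0$, because all coefficients of $g'$ in polar coordinates are nondecreasing in $r$.

Using polar coordinates $(r,\omega)$ on $\mathbb H^l$, put
$$z=\frac{e^{-t}}{\cosh r},\qquad y=e^{-t}(\tanh r)\,\omega .$$
Then $\{r\le r_0\}=\{|y|\le z\sinh r_0\}$. For $t\le0$ we have
$$g'=z^{-2}(dz^2+dy^2+g_S),\qquad \rho'=1/z. \tag{3.1}$$

**Step 2: a convex funnel.** Choose a smooth function $\Phi$ on $[0,\infty)$ and a number $R$ such that:

- $\Phi(\tau)=\tau^2/\sinh^2r_0$ for $\tau\le2\sinh r_0$;
- $\Phi'>0$ on $(0,R)$, and $\Phi''\ge-1$ everywhere;
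- $\Phi$ equals a constant $Z^2$ on $[R,\infty)$.

Choose a metric $h$ on $N$ equal to $g_S+dy^2$ on $S^{k-1}\times\{|y|\le R+1\}$. Regard $\Phi(|y|)$ as a function on $N$, extended by $Z^2$. Then $\operatorname{Hess}_h\Phi\ge-h$.

Apply Lemma 2.1 with this $h$ and with $e^{-s_0}>Z$. In the coordinate $z=e^{-s}$, the end has $g=z^{-2}(dz^2+h)$ and $\rho=1/z$. Let
$$\Omega=W\cup\{\Phi-z^2\le0\}.$$
On vectors tangent to $\partial\Omega$, the conformal change formula gives
$$\operatorname{Hess}_g(\Phi-z^2)=\operatorname{Hess}_h\Phi-2dz^2+2(dz^2+h)=\operatorname{Hess}_h\Phi+2h\ge0.$$
Thus $\partial\Omega$ is convex.

Where $z<2$, the domain $\Omega$ is exactly the tube $\{r\le r_0\}$. Replace $(g,\rho)$ by $(g',\rho')$ on its part $t\ge0$. This is smooth by (3.1). Discard the part $t>2$, and call the resulting compact domain $\Omega'$.

**Step 3: the potential and the cap.** The Hessian of $\rho$ is positive definite on the compact set $\Omega'\setminus\operatorname{int}W$. Hence $f=f_0+\lambda\rho$ has $\operatorname{Ric}_f>0$ on all of $\Omega'$ for large $\lambda$. Fix such a $\lambda$.

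For $1\le t\le2$, the weighted metric is the product of
$$\big([1,2]\times S^{k-1},\ dt^2+e^{2t}g_S,\ \lambda e^t\big)\quad\text{and}\quad\big(B_{r_0},\ g_{\mathbb H^l},\ \lambda\sigma\big).$$
Each factor therefore has positive Bakry–Émery curvature. Since $k-1\ge2$, we can cap the first factor by Lemma 2.2, leaving the second unchanged. The product still has $\operatorname{Ric}_f>0$, and its side $D^k\times\partial B_{r_0}$ is convex.

We obtain a compact manifold with smooth convex boundary and $\operatorname{Ric}_f>0$. The cross-sections of the funnel are $S^{k-1}$ times round balls in $y$. So the funnel and the cap together form $D^k\times D^l$, attached by the given embedding with its corner smoothed. The manifold is $W^+$. ∎

## 4. Removing a handle

We now prove the converse in Theorem C. As in Gromov–Lawson surgery [GL], the construction takes place in a thin tube, where a Euclidean model dominates the errors.

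**Lemma 4.1.** *Let $k\ge3$ and $p\ge0$. There are $r_*>0$ and radial functions $A,B,F$ on $\{y\in\mathbb R^k:r=|y|\ge r_*\}$, with $A,B>0$, having the following properties for the metric*
$$\hat g=(1+B)\,dx^2+(1+A)\,dy^2,\qquad x\in\mathbb R^p.$$

1. *The $j$-th derivatives of $A,B,F$ are $O(r^{-1/2-j})$ for $j=0,1,2$.*
2. *$\operatorname{Ric}_{\hat g}+\operatorname{Hess}_{\hat g}F\ge c\,r^{-5/2}(dx^2+dy^2)$ for some $c>0$.*
3. *The boundary $r=r_*$ is strictly convex.*

*Proof.* Put $\kappa=k-2\ge1$, $v=r^{-1/2}$, $\phi=2v$ and $w=1/r$. Choose $\delta>0$ with $p\delta^2\le1/4$, and set
$$\hat g=e^{2\delta\phi}dx^2+e^{2\phi}dy^2,\qquad F=(\kappa+p\delta)\phi+w.$$
Property (1) is clear. By the warped product and conformal change formulas, the Bakry–Émery tensor is block diagonal. In terms of Euclidean operators, its $y$-block is
$$-(\Delta\phi)\,dy^2-(\kappa+p\delta^2)\,d\phi^2+\nabla^2w-2\,d\phi\,dw+\langle d\phi,dw\rangle\,dy^2,$$
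and its $x$-block is
$$-\delta e^{2(\delta-1)\phi}\big(\Delta\phi-\langle d\phi,dw\rangle\big)\,dx^2.$$
We have $\phi'=-r^{-3/2}$ and $\Delta\phi=-(\kappa-\frac12)r^{-5/2}$. The Euclidean eigenvalues are therefore $r^{-5/2}$ times
$$\begin{aligned}
&\kappa(1-v)-\tfrac12+2v-v^2-p\delta^2v&&\text{(radial direction)},\\
&\kappa-\tfrac12-v+v^2&&\text{(spherical directions)},\\
&\delta e^{4(\delta-1)v}\big(\kappa-\tfrac12+v^2\big)&&\text{($x$-directions)}.
\end{aligned}$$
For $0\le v\le1$, the first is at least $\frac14+v-v^2$, the second is at least $\frac14$, and the third is positive. By continuity, (2) holds on $r\ge r_*$ for some $r_*<1$.

At $r_*$ we have $(re^\phi)'=e^\phi(1-v)<0$ and $(e^{\delta\phi})'<0$. The outward normal points towards decreasing $r$, so (3) holds. ∎

Suppose now that $W^+$ is positive. Write the handle as $S\times D^k$ with coordinates $(x,y)$, where $S=D^p$ is the cocore and $p=n-k$. Deleting a thin tube around $S$ and rounding corners gives $W$.

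**Step 1: coordinates.** If $p>0$, choose a collar of $\partial W^+$ which, for small $|y|$, is the product of a collar of $\partial S$ with the $y$-disc. By Lemma 2.1 and uniqueness of collars, we may assume that near $\partial W^+=\{s=0\}$ the metric is $ds^2+e^{2s}h$. We choose $h=h_{\partial S}+dy^2$ near $\partial S$.

We may also assume that at all points of $S$
$$g=g_1(x)+\omega(x)^2dy^2,$$
where $g_1$ is the induced metric on $S$, $\omega>0$, and $\omega=e^s$ near $\partial S$. To arrange this, project the frame $\partial_{y_i}$ onto $TS^\perp$, orthonormalize it, and multiply it by $\omega$. Then change the tubular coordinates to induce this frame. No change is needed near $\partial S$.

**Step 2: inserting the model.** On $r=|y|\ge\varepsilon r_*$ put
$$b=B(y/\varepsilon)\,g_1+A(y/\varepsilon)\,\omega^2dy^2,\qquad K=\big(b,\,F(y/\varepsilon)\big),\qquad U=(g,f).$$
Write $\mathcal R$ for the Bakry–Émery tensor of a pair. We claim that there is $r_1>0$, independent of $\varepsilon$, such that
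$$\mathcal R(U+K)>0\qquad\text{for }\varepsilon r_*\le r\le r_1. \tag{4.1}$$

Fix a point $(x_0,y)$, and put $\theta=(\varepsilon/r)^{1/2}\le r_*^{-1/2}$. Let $g^0$ be the constant metric $g(x_0,0)$, and let $U^0=(g^0,0)$. Let $K^0=(b^0,F(y/\varepsilon))$ be obtained from $K$ by freezing $g_1$ and $\omega$ at $x_0$. Up to scaling and a linear change of coordinates, $U^0+K^0$ is the model of Lemma 4.1. Hence
$$\mathcal R(U^0+K^0)\ge c'\theta r^{-2}g^0 .$$
Here and below the constants are independent of $\varepsilon,x_0,y$.

At the chosen point, $K=K^0$ and $g-g^0=O(r)$. Moreover
$$\partial^jK,\ \partial^jK^0=O(\theta r^{-j}),\qquad \partial^j(K-K^0)=O(\theta r^{1-j})\qquad(j\le2).$$
In coordinates, $\mathcal R(U)=L_g(\partial^2U)+Q_g(\partial U,\partial U)$, where $L_g$ is linear, $Q_g$ is symmetric bilinear, and both depend smoothly on the matrix $g$. All the metrics involved lie in a fixed compact set of positive definite matrices.

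The $L$-terms of $\mathcal R(U+K)-\mathcal R(U)-\mathcal R(U^0+K^0)$ are
$$(L_{g+b}-L_g)\partial^2U+(L_{g+b}-L_{g^0+b^0})\partial^2K+L_{g^0+b^0}\partial^2(K-K^0)=O(\theta/r).$$
The $Q$-terms are
$$(Q_{g+b}-Q_g)(\partial U,\partial U)+2Q_{g+b}(\partial U,\partial K)+\big[Q_{g+b}(\partial K,\partial K)-Q_{g^0+b^0}(\partial K^0,\partial K^0)\big].$$
These are $O(\theta)$, $O(\theta/r)$ and $O(\theta^2/r)$ respectively. Consequently
$$\mathcal R(U+K)\ge\mathcal R(U)+\theta r^{-2}(c'-Cr)\,g^0,$$
which proves (4.1).

Decrease $r_1$ so that $\{r\le2r_1\}$ lies in the coordinate tube. Let $\chi(r)\in[0,1]$ be a cutoff equal to 1 for $r\le r_1$ and to 0 for $r\ge2r_1$. On $r_1\le r\le2r_1$ we have $\chi K\to0$ in $C^2$ as $\varepsilon\to0$. Thus, for small $\varepsilon$, we have $\mathcal R(U+\chi K)>0$ on $W^+\setminus\{r<\varepsilon r_*\}$.

**Step 3: the boundary.** Dilate the coordinates about $(x_0,0)$ by $1/\varepsilon$ and rescale the metric accordingly. Near the new face $r=\varepsilon r_*$, it converges in $C^1$ to a homothetic copy of the model, uniformly in $x_0$. So this face is strictly convex for small $\varepsilon$.

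Inside the tube and near the old face $s=0$, the new metric has the form
$$\tilde B(y)\,(ds^2+e^{2s}h_{\partial S})+\tilde A(y)\,e^{2s}dy^2$$
with $\tilde A,\tilde B>0$. The second fundamental form of $s=0$ is $\tilde B^{-1/2}$ times its induced metric. Outside the tube the old face is unchanged. The two strictly convex faces meet transversally, so we can round their corner. Hence $W$ is positive, and Theorem C is proved. ∎

## 5. Proofs of Theorems D and A

A *2-handlebody* will mean a manifold built from one 0-handle and handles of indices 1 and 2. The next lemma is the familiar stable uniqueness of thickenings of 2-complexes; compare [KS]. We include a proof that covers $n=5$. The symbol $\natural$ denotes boundary connected sum.

**Lemma 5.1.** *Let $W,W'$ be 2-handlebodies of dimension $n\ge5$ and of the same type. Then, for some $j,j'\geq 0$,*
$$W\natural\, j(S^2\times D^{n-2})\cong W'\natural\, j'(S^2\times D^{n-2}).$$

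*Proof.* Identify the two types with $(\Gamma,w_1,w_2)$. Add cancelling pairs of 1- and 2-handles so that the 1-handles of $W$ and $W'$ represent the same list of elements of $\Gamma$. Corresponding 1-handles have the same orientation character. We can therefore identify the two 1-handlebodies with a single manifold $H$, compatibly with the surjections $\pi_1H\to\Gamma$.

When $w_2\ne\infty$ we refine this identification. For an $n$-manifold $Y$, let $\hat\pi(Y)$ be the fundamental group of the oriented frame bundle of $TY\oplus\det TY$. The subgroup coming from the fibre is $\mathbb Z/2$ if the universal cover of $Y$ is spin, and is trivial otherwise. Both $\hat\pi(W)$ and $\hat\pi(W')$ are the central extension $\hat\Gamma$ of $\Gamma$ with class $w_2+w_1^2$.

The two surjections $\hat\pi(H)\to\hat\Gamma$ differ by a homomorphism $\pi_1H\to\mathbb Z/2$. Twisting a 1-handle by the nontrivial loop in $SO(n-1)$ changes this homomorphism on just the corresponding generator. So we may assume that the two surjections agree.

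In either case, make the two families of attaching circles in $\partial H$ disjoint. Attach both families of 2-handles to obtain a manifold $Z$. If $w_2\ne\infty$, van Kampen's theorem gives $\hat\pi(Z)=\hat\Gamma$, so the universal cover of $Z$ is spin.

The pair $(W,\partial W)$ is 2-connected, because the dual handles have index at least $n-2\ge3$. The attaching circles of $W'$ are null-homotopic in $W$, and hence in $\partial W$. Since $\dim\partial W\ge4$, they form a trivial link. It follows that
$$Z\cong W\natural E_1\natural\cdots\natural E_j,$$
where each $E_i$ is one of the two linear $D^{n-2}$-bundles over $S^2$.

If $w_2\ne\infty$, each $E_i$ is spin, and so is trivial. If $w_2=\infty$, there is a map $S^2\to\partial W$ on which $w_2$ is nonzero. Sweep a trivial circle over this sphere. By general position this is an isotopy from the circle to itself, and it interchanges the two framings. So in this case too each $E_i$ may be replaced by the trivial bundle.

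The same argument applies with $W'$ in place of $W$. ∎

**Proof of Theorem D.** Choose handle decompositions of $M$ and $M'$, ordered by index, each with one 0-handle. Their 2-handlebodies $W,W'$ have the same type as $M,M'$. By Theorem C, $M$ is positive exactly when $W$ is, and likewise for $M'$.

Attaching a cancelling 3-handle to $W\natural(S^2\times D^{n-2})$ gives $W$. By Theorem C again, this stabilization does not affect positivity. Lemma 5.1 finishes the proof. ∎

**Lemma 5.2.** *The disc bundle of a vector bundle $E$ over a positive manifold $V$ is positive.*

*Proof.* Take $(g,f)$ on $V$ with strictly convex boundary. Choose a Euclidean structure and a metric connection on $E$, and let $g_{\rm vert}$ be the resulting vertical metric. Suppressing pullbacks, put
$$g_E=(1+\delta|y|^2)\,g+g_{\rm vert},\qquad f_E=f+|y|^2.$$
For $\delta=0$ the fibres are flat and totally geodesic, and the O'Neill tensor vanishes along the zero section. There the Bakry–Émery tensor is $\operatorname{Ric}_f\oplus2g_{\rm vert}>0$. It remains positive near the zero section for a fixed small $\delta>0$.

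We have $\operatorname{Hess}(|y|^2/2)=\delta|y|^2g+g_{\rm vert}$, so the hypersurfaces $|y|=\varepsilon$ are strictly convex. If $\partial V\neq\emptyset$, choose a defining function $\psi\le0$ for $\partial V$ with positive Hessian near $\partial V$. Then $\psi+|y|^2$ has positive Hessian near the boundary of the zero section. For small $\varepsilon$, round the corner of $\{|y|\le\varepsilon,\ \psi+|y|^2\le0\}$. ∎

**Proof of Theorem A.** Let $\Gamma=\pi_1X$. By Theorem D, it suffices to realize each type $(\Gamma,w_1,w_2)$ by a positive compact $n$-manifold.

Let $V$ be the boundary connected sum of a 2-handlebody of $X$ with $S^2\times D^{d-2}$. It is positive by Theorem C. It is homotopy equivalent to a 2-complex $K\vee S^2$ with fundamental group $\Gamma$.

On a 2-complex, every pair of mod 2 classes of degrees one and two occurs as the Stiefel–Whitney classes of a rank two bundle. Indeed, start with the sum of a suitable line bundle and a trivial line. Then adjust $w_2$ on individual 2-cells by pinching off spheres carrying the Hopf bundle.

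We can thus choose a bundle $E\to V$ of rank $n-d\ge2$ for which $TV\oplus E$ has any prescribed first two Stiefel–Whitney classes. Prescribe the pullbacks of $w_1$ and $w_2$. If $w_2=\infty$, prescribe instead a second class that is nonzero on $S^2$. The disc bundle of $E$ has the required type, and it is positive by Lemma 5.2.

The simply connected case is $X=S^3$. ∎

## 6. Proof of Theorem B

We use the following standard facts about Clifford-linear Dirac operators. See [LM, II.7 and III.16] and, for the $\mathrm{Pin}^+$ case, [Fr].

A closed spin $n$-manifold has an index in $KO_n$, and a closed $\mathrm{Pin}^+$ $n$-manifold has an index in $KO_{n-1}$. Twisting by a quaternionic line bundle lowers the degree by four. These indices are bordism invariants of the manifold with its bundle. They are multiplicative under products with a spin factor, and they vanish when the operator has trivial kernel.

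The nonbounding spin circle has index $\eta\ne0$ in $KO_1$. So does the Klein bottle $K^2$ with a nonbounding $\mathrm{Pin}^+$ structure. If $\beta\in KO_8$ is the Bott class, then $\eta\beta^j$ and $\eta^2\beta^j$ are nonzero for all $j\geq 0$.

The following lemma combines the Lichnerowicz formula with a standard Chern–Weil identity from special holonomy.

**Lemma 6.1.** *Let $M$ be closed and connected, with finite fundamental group and $p_1(M)=0$ rationally. Suppose that one of these indices, untwisted or twisted by a flat $Sp(1)$-bundle, is nonzero. Then $M$ has no metric with $\operatorname{Scal}\ge0$.*

*Proof.* For such a metric, the Lichnerowicz formula shows that a nonzero element of the kernel is parallel. Lift it to the compact universal cover and normalize it to a unit section $\psi$.

The twisting bundle is flat, so the Riemannian curvature 2-forms satisfy $\Omega_{ij}\cdot\psi=0$. The Clifford square of a 2-form $\Omega$ is $\Omega\wedge\Omega-|\Omega|^2$. Hence
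$$\Big\langle\sum_{i,j}(\Omega_{ij}\wedge\Omega_{ij})\cdot\psi,\ \psi\Big\rangle=\sum_{i,j}|\Omega_{ij}|^2 .$$
The form $\sum\Omega_{ij}\wedge\Omega_{ij}$ represents a multiple of $p_1$, so it is exact. The left side is its inner product with a parallel 4-form, and therefore has integral zero. Thus the metric is flat, which is impossible when $\pi_1M$ is finite. ∎

**Dimension five.** Let $I\subset Sp(1)$ be the binary icosahedral group. It has order 120 and $H_1(I;\mathbb Z)=H_2(I;\mathbb Z)=0$.

Since $\Omega_5^{\rm Spin}=0$, the only term of total degree five in the Atiyah–Hirzebruch spectral sequence for $\Omega_*^{\rm Spin}(BSp(1))$ is
$$E^2_{4,1}=H_4(BSp(1);\mathbb Z/2)=\mathbb Z/2.$$
It is represented by $S^4\times S^1$, with the Hopf bundle on $S^4$ and the nonbounding circle. The twisted index of this manifold is $\eta$. This is the invariant behind Witten's $SU(2)$ anomaly [Wi].

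The fibre inclusion $S^3\to S^3/I$ of the sphere bundle over $BI$ has even degree. By the Gysin sequence, the mod 2 Euler class of this bundle is nonzero. So $H_4(BI;\mathbb Z/2)\to H_4(BSp(1);\mathbb Z/2)$ is onto.

In the spectral sequence for $BI$, all differentials leaving position $(4,1)$ vanish. The targets $E_{2,2}$ and $E_{1,3}$ are zero, and $E_{0,4}$ splits off. Hence there is a closed spin manifold $Y_5\to BI$ with twisted index $\eta$.

By spin surgeries on 0- and 1-spheres over $BI$, we may assume that $Y_5$ is connected and $\pi_1Y_5=I$. Then $H^4(Y_5;\mathbb Q)=0$ by Poincaré duality.

**All dimensions.** For each $k\ge2$ there is a closed connected almost parallelizable manifold $Y_{4k}$ with nonzero $\hat A$-genus [MK]. It is spin and has $p_1=0$. We may choose $B=Y_8$ with $\hat A(B)=1$, so that its index is $\beta$. The following table covers all $n\ge5$.

| $n$ | $Y$ | $\Gamma$ | index |
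|---|---|---|---|
| $4k\ge8$ | $Y_{4k}$ | $1$ | nonzero |
| $8j+1$ | $B^j\times S^1$ | $1$ | $\eta\beta^j$ |
| $8j+2$ | $B^j\times S^1\times S^1$ | $1$ | $\eta^2\beta^j$ |
| $8j+3$ | $B^j\times S^1\times K^2$ | $\mathbb Z/2$ | $\eta^2\beta^j$ |
| $8j+5$ | $B^j\times Y_5$ | $I$ | $\eta\beta^j$ |
| $8j+6$ | $B^j\times Y_5\times S^1$ | $I$ | $\eta^2\beta^j$ |
| $8j+7$ | $B^j\times Y_5\times K^2$ | $I\times\mathbb Z/2$ | $\eta^2\beta^j$ |

In each row there is an evident surjection $\pi_1Y\to\Gamma$, in which a factor $\mathbb Z/2$ records the orientation character. In the last three rows the index is twisted by the flat bundle coming from $I\subset Sp(1)$.

Kill the kernel of this surjection by finitely many surgeries on circles. The circles preserve orientation, and we frame them so that the spin or $\mathrm{Pin}^+$ structure extends over the trace. The flat bundle also extends. We obtain a closed manifold $M$ with $\pi_1M=\Gamma$ and the same nonzero index.

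Each $Y$ has $p_1=0$ rationally. The trace is obtained from $Y\times[0,1]$ by attaching 2-handles, so its $H^4$ injects into $H^4(Y)$. Therefore $p_1(M)=0$ rationally. By Lemma 6.1, $M$ has no metric with $\operatorname{Scal}\ge0$.

Finally, $M$ admits $\operatorname{Ric}_f>0$ by Theorem A, applied with $X=S^3$, $\mathbb{RP}^3$, $S^3/I$ or $(S^3/I)\times\mathbb{RP}^2$. The last choice has $d=5$ and is needed only for $n\ge7$. ∎

## 7. Proof of Theorem E

Let $X$ be the universal cover of $M$, which is compact. Let $\mu$ be the product measure on $X\times X$ defined by $e^{-f}d\mathrm{vol}$. Off the cut locus, a pair $(x,y)$ has a unique midpoint $c(x,y)$.

The next lemma is a doubling inequality that does not involve $f$. The use of sine and cosine test fields is taken from Bamler's two-point distance estimate [Ba].

**Lemma 7.1.** *For every Borel set $E\subset X$ and every $R>0$,*
$$\mu\{c\in E,\ d\le R\}\le2^{2n-1}\,\mu\{c\in E,\ d\le R/2\}.$$

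*Proof.* Let $\gamma$ be the minimizing segment from $x$ to $y\notin\operatorname{Cut}(x)$, of length $d>0$. Use the index form to bound $\Delta_yd$ and $\Delta_xd$, with parallel normal fields multiplied by $\sin(\pi t/2d)$ and $\cos(\pi t/2d)$ respectively. Adding the two bounds gives
$$\Delta_xd+\Delta_yd\le\frac{(n-1)\pi^2}{4d}-\int_0^d\operatorname{Ric}(\gamma',\gamma')\,dt.$$
Also
$$\langle\nabla f,\nabla_xd\rangle+\langle\nabla f,\nabla_yd\rangle=\int_0^d\operatorname{Hess}f(\gamma',\gamma')\,dt.$$
Since $\operatorname{Ric}_f\ge0$, we obtain $\operatorname{div}_\mu\nabla d\le(n-1)\pi^2/(4d)$.

Parametrize these pairs as $(\gamma_v(-r),\gamma_v(r))$, where $v$ is a unit vector at the midpoint and $r=d/2$. For fixed $v$, the admissible values of $r$ form an interval starting at 0. Write $\mu=J(v,r)\,dv\,dr$, and put $J=0$ beyond this interval. Since $\partial_r=\nabla d$, on the interval we have
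$$\partial_r\log J\le\frac{(n-1)\pi^2}{8r}\le\frac{2n-2}{r}.$$
Hence $J(v,r)\le2^{2n-2}J(v,r/2)$ for all $r>0$. Integrate over $r\le R/2$ and over the unit vectors based in $E$. ∎

Let $\Gamma$ be a nontrivial subgroup of $\pi_1M$, and put $D(x)=\max_{\gamma\in\Gamma}d(x,\gamma x)$. This function is positive, $\Gamma$-invariant and 2-Lipschitz. Define
$$m(a,R)=\mu\{D(c)\le a,\ d\le R\}.$$
The function $a^{-2n}m(a,a/14)$ is upper semicontinuous, vanishes for small $a$, and tends to zero at infinity. Fix $a$ at which it attains its positive maximum, and put $m_0=m(a,a/14)$. Lemma 7.1 and maximality give
$$m(a/2,a/14)\le2^{2n-1}m(a/2,a/28)\le m_0/2.$$
Thus the set
$$P=\{a/2<D(c)\le a,\ d\le a/14\}$$
has measure at least $m_0/2$. For $(x,y)\in P$ we have $3a/7<D(x)\le15a/14$.

For $\gamma\in\Gamma$, let $P_\gamma=\{(\gamma x,y):(x,y)\in P\}$. It has the same measure as $P$. Its pairs have distance at most $16a/14\le2a$, and their midpoints have $D\le15a/14+2a\le28a$. Up to null sets, all the $P_\gamma$ therefore lie in a single set of measure
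$$m(28a,2a)\le28^{2n}m_0 .$$
So some pair $(x,y)$ belongs to $P_\gamma$ for at least $|\Gamma|/(2\cdot28^{2n})$ elements $\gamma$.

Fix one such element $\gamma_0$, and put $x_0=\gamma_0^{-1}x$. Let $T$ be the set of all $\gamma^{-1}\gamma_0$, where $\gamma$ runs over these elements. Each element of $T$ moves $x_0$ by at most $a/7$. A product of three of them moves $x_0$ by at most $3a/7<D(x_0)$. Hence $T^3\ne\Gamma$.

Let $\ell$ be the least dimension of a nontrivial complex representation of $\Gamma$. Gowers' theorem [Go], in the form given by Nikolov and Pyber [NP, Corollary 1], states that $|T|>|\Gamma|/\ell^{1/3}$ implies $T^3=\Gamma$. Therefore $\ell^{1/3}\le2\cdot28^{2n}$. ∎

## 8. The finite-dimensional threshold

Put $\operatorname{Ric}_f^q=\operatorname{Ric}_f-q^{-1}df\otimes df$. Li defines $q_{\rm BE}(M)$ as the infimum of the $q>0$ for which $M$ admits $\operatorname{Ric}_f^q>0$. For a homotopy sphere $\Sigma$ with nonzero $\alpha$-invariant he shows that $4\le q_{\rm BE}(\Sigma)<\infty$, and asks whether $q_{\rm BE}(\Sigma)=4$. A standard conformal argument shows that this never happens.

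**Proposition 8.1.** *If a closed connected manifold $M^n$, $n\ge3$, has no metric of positive scalar curvature, then*
$$q_{\rm BE}(M)\ge\frac{4(n-1)}{n-2}>4.$$

*Proof.* Suppose $\operatorname{Ric}_f^q>0$, and put $u=e^{-f/q}$. Then
$$(-q\Delta+\operatorname{Scal})u=u\operatorname{tr}\operatorname{Ric}_f^q>0.$$
So $-q\Delta+\operatorname{Scal}$ has positive first eigenvalue. If $q\le4(n-1)/(n-2)$, the conformal Laplacian does too. Then $g$ is conformal to a metric of positive scalar curvature. ∎

By compactness, $q_{\rm BE}$ is finite for every manifold in Theorem A. Thus $4(n-1)/(n-2)\le q_{\rm BE}<\infty$ both for Li's spheres and for the manifolds of Theorem B.
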